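\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\dual}[1]{{#1}^\star}
\newcommand{\nm}[1]{\lVert #1\rVert}
\title{\MakeUppercase{Longer Cycles in Cubic Graphs and Larger Collinear Sets}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every 3-connected cubic graph with $n$ vertices has a cycle of length at least $n^{5/6}$. The best exponent known before was $0.8$. A weighted form of this bound gives every $n$-vertex planar graph, whatever its degrees, a collinear set of size $\Omega(n^{5/6})$. In the other direction, we construct 3-connected cubic planar graphs of circumference $O(n^{0.9832})$, improving the 1973 bound of Gr\"unbaum and Walther.
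\end{abstract}

\section{Introduction}

All graphs here are finite and simple. The \emph{circumference} $c(H)$ of a graph $H$ is the maximum length of a cycle in $H$. A set of vertices of a planar graph $G$ is \emph{collinear} if some crossing-free straight-line drawing of $G$ puts all of them on one line. We write $\dual{G}$ for the dual of a plane graph $G$. Our main result, proved in Section~\ref{sec:main}, does not require planarity.

\begin{thm}\label{thm:main}
In a 3-connected cubic graph with $n$ vertices, every edge lies on a cycle of length at least $n^{5/6}$.
\end{thm}

The question of how long a cycle such a graph must have began with Tait's conjecture that the planar ones are Hamiltonian, which Tutte \cite{tutte} refuted. Barnette \cite{barnette} proved the lower bound $\Omega(\log n)$. Bondy and Simonovits \cite{bs} raised it to $\exp(\Omega(\sqrt{\log n}))$ and found non-planar examples of circumference $O(n^{\log_9 8})$, where $\log_9 8\approx0.946$. The first polynomial lower bound is Jackson's \cite{jackson}, with exponent $0.694$. Bilinski, Jackson, Ma, and Yu \cite{bjmy} reached $0.753$, and Liu, Yu, and Zhang \cite{lyz} reached $0.8$. To our knowledge this was the record, even for planar graphs.

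Dujmovi\'c and Morin \cite{dm} showed that these bounds matter in graph drawing. They proved that a triangulation $G$ of maximum degree $\Delta$ has a collinear set of size $\Omega(c(\dual{G})/\Delta^4)$. This gives $\Omega(n^{0.8}/\Delta^4)$ for planar graphs of maximum degree $\Delta$, where the general bound was $\Omega(\sqrt n)$ \cite{bose}. They singled out better circumference bounds as one route to further progress. Theorem~\ref{thm:main} provides such a bound. Its proof also allows weights on vertices and edges, and in Section~\ref{sec:collinear} we use this to transfer the new exponent to all planar graphs.

\begin{thm}\label{thm:collinear}
Every $n$-vertex planar graph has a collinear set of size $\Omega(n^{5/6})$.
\end{thm}

Collinear sets are \emph{free}: their vertices can be drawn on any given point set of the right size \cite{free}. A planar graph with a free set of size $k$ can be untangled, starting from any straight-line drawing, with at least $\sqrt k$ vertices left in place (see \cite{bose} and \cite[Lemma~1]{survey}). So every $n$-vertex planar geometric graph can be untangled while $\Omega(n^{5/12})$ vertices stay fixed. This should be compared with $\Omega(n^{1/4})$ in general \cite{bose}, $\Omega(n^{0.4})$ for bounded degree \cite{dm}, and the upper bound $O(n^{0.4948})$ \cite{ctu}. Other applications of free sets are surveyed in \cite{survey}.

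For cubic \emph{planar} graphs, the best upper bound on the exponent has been $\log_{23}22\approx0.9858$, due to Gr\"unbaum and Walther \cite{gw}. Section~\ref{sec:upper} lowers it.

\begin{thm}\label{thm:upper}
There are arbitrarily large $n$-vertex 3-connected cubic planar graphs of circumference $O(n^\sigma)$, where $\sigma=\log_{117}108<0.9832$.
\end{thm}

Ravsky and Verbitsky \cite{rv} observed that a collinear set in a triangulation $G$ has size at most $c(\dual{G})$. Hence the duals of these graphs have no collinear set larger than $O(n^{0.9832})$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We use the inductive framework of \cite{jackson,bjmy,lyz}: contract one side of a 3-edge-cut to a weighted vertex, or lengthen a partial cycle by deleting an edge next to it. Those papers keep one weight for each vertex or edge, and ask for a cycle through two given edges. We keep \emph{three} weights for each vertex, one for each way of passing through it, and we bound the \emph{average} weight of two cycles. With these changes the structural case analysis almost disappears. What remains is a numerical inequality.

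Let $H$ be a 3-connected cubic graph. For an edge $h$, let $H\ominus h$ be obtained by deleting $h$ and suppressing its ends. A 3-edge-cut is \emph{nontrivial} if both sides have more than one vertex. We use two standard facts.
\begin{enumerate}
\item[(F1)] The edges of a nontrivial 3-edge-cut form a matching, and contracting either side gives a smaller 3-connected cubic graph.
\item[(F2)] If $H\ne K_4$ has no nontrivial 3-edge-cut, then $H$ is triangle-free and every $H\ominus h$ is a 3-connected cubic graph. (A cut of size at most 2 in $H\ominus h$ would give, with $h$, a nontrivial cut of size at most 3 in $H$.)
\end{enumerate}

\subsection{Weights, Roots, Tips, and Guards}

Set
\[
 q=6/5,\qquad \kappa=2^{-5/6}=0.56123\ldots,\qquad \mu=0.81,\qquad
 \nm{a_1,\ldots,a_k}=\Bigl(\sum_i a_i^q\Bigr)^{1/q}.
\]
Note that $\nm{\kappa,\kappa}=1$. Replacing two non-negative entries by their sum cannot decrease the norm. Lowering entries by a total of $d$ decreases it by at most $d$. We use both facts without comment.

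A \emph{weighting} $w$ gives a number $w(h)\ge0$ to each edge $h$, and a number $w(v,h)\ge0$ to each vertex $v$ and edge $h$ at $v$. A cycle \emph{earns} $w(h)$ on each edge $h$ that it uses. At each vertex $v$ that it visits it earns $w(v,h)$, where $h$ is the edge at $v$ that it \emph{omits}. The total is the \emph{weight} of the cycle.

Let the three numbers at $v$ be $m_1\le m_2\le m_3$. We call $m_1$ the \emph{base} of $v$ and $m_2-m_1$ its \emph{bonus}. The \emph{favourite edge} of $v$ is an edge $h$ with $w(v,h)=m_1$. A cycle through $v$ earns at least the base there, and at least the base plus the bonus if it uses the favourite edge. The \emph{value} of $v$ is
\[ |v|=(m_1+m_2)/2. \]
The \emph{entries} of $w$ are the numbers $|v|$ and $\kappa w(h)$, over all vertices and edges, and $\nm{w}$ is the norm of this list. For a vertex set $X$, $\nm{w-X}$ is the norm of the list without the entries $|v|$, $v\in X$.

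An \emph{instance} consists of $H$, $w$, a \emph{root} vertex $r$, and an edge $e=rs$, such that $w$ is zero at $r$ and on the three edges at $r$. The vertex $s$ is the \emph{tip}, and the other neighbours $t_1,t_2$ of $r$ are the \emph{guards}. Let $\ell_j$ be the maximum weight of a cycle through $e$ and $rt_j$, and put
\[ E=(\ell_1+\ell_2)/2. \]
For a guard $t$, define
\[ \tau(t)=\tfrac12\Bigl(w(t,rt)+\min_{h\ne rt}w(t,h)\Bigr)\ \ge\ |t|. \]

\begin{prop}\label{prop}
Every instance satisfies
\begin{enumerate}
\item[(a)] $E\ge\tau(t_1)+\tau(t_2)+\mu\nm{w-\{t_1,t_2\}}$;
\item[(b)] $E\ge\nm{w}$.
\end{enumerate}
\end{prop}

Theorem~\ref{thm:main} follows from (b). Let $r$ be an end of the given edge $e$, put $w(v,h)=1$ for all $v\ne r$, and let all other weights be zero. Then some cycle through $e$ has at least $1+(n-1)^{5/6}\ge n^{5/6}$ vertices.

We prove (a) and (b) together by induction on $|V(H)|$, so assume that both hold for smaller graphs. Part (a) collects two vertices in full and pays a factor $\mu$ on everything else. For (b), we try to move the tip one step forward. This can fail only if the two vertices ahead of the tip are heavy. In that case we move the root so that these two vertices become the guards, and apply (a).

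\subsection{Small Cuts and the Smallest Graph}

\begin{lem}
Proposition~\ref{prop} holds if $H$ has a nontrivial 3-edge-cut.
\end{lem}

\begin{proof}
Let $Y$ be the side that avoids $r$. Let $H_Y$ be obtained by contracting the other side to a root, and let $w_Y$ be the weighting that $H_Y$ inherits, with zero on the root and the cut edges. Now contract $Y$ in $H$ to a vertex $v$. For each cut edge $k$, let $w(v,k)$ be the maximum weight of a cycle in $H_Y$ through the other two cut edges. Every cycle through $r$ in the contracted graph lifts to a cycle of the same weight in $H$.

The average of any two of the numbers $w(v,k)$ is the quantity $E$ for $H_Y$, with the third cut edge in the role of $e$. So (b) for $H_Y$ gives $|v|\ge\nm{w_Y}$. Induction on the contracted graph now proves (b), and it proves (a) if $Y$ contains no guard.

Suppose $Y$ contains a guard $t$. Then $rt$ is a cut edge and, by (F1), the other guard is not in $Y$. Apply (a) to $H_Y$ twice, with each cut edge other than $rt$ in the role of $e$. Both times $t$ is a guard, and the second guard $t'$ contributes $\tau(t')\ge\mu|t'|$. It follows that
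\[ \tau(v)\ge\tau(t)+\mu\nm{w_Y-\{t\}}. \]
Part (a) for the contracted graph and the triangle inequality finish the proof.
\end{proof}

\begin{lem}
Proposition~\ref{prop} holds if $H=K_4$.
\end{lem}

\begin{proof}
Let $d_j=w(st_j)$, with $d_1\ge d_2$. Averaging the cycles $rst_1t_2$ and $rst_2t_1$ gives
\[ E\ge\tau(t_1)+\tau(t_2)+|s|+w(t_1t_2)+(d_1+d_2)/2. \]
Since $\mu\kappa<1/2$, this implies (a).

For (b), put $W=|t_1|+|t_2|+|s|+w(t_1t_2)$ and $D=d_1-d_2$. The cycles $rst_1$ and $rst_1t_2$ show that $E\ge d_1$. Hence
\[ E\ge d_2+\max\{D,\ W+D/2\},\qquad\text{while}\qquad \nm{w}\le d_2+\nm{W,\kappa D}. \]
If $W\le\kappa D$, then $\nm{W,\kappa D}\le D$. Otherwise, by convexity,
\[ (W+D/2)^q\ge W^q+0.6\,W^{1/5}D\ge W^q+0.6\,\kappa^{1/5}D^q\ge W^q+(\kappa D)^q. \qedhere \]
\end{proof}

For the rest of the section, (F2) applies to $H$.

\subsection{Entering and Skipping}

Let $v$ be a vertex with bonus $b$, and let $h$ be an edge at $v$. The \emph{profile} of $v$ seen from $h$ is a triple $(x,y,z)$. Here $x$ is the base of $v$. If $h$ is the favourite edge of $v$ then $(y,z)=(w(h)+b,\,0)$, and otherwise $(y,z)=(w(h),\,b)$. We use two operations.
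\begin{enumerate}
\item To \emph{enter} $v$ through $h$, when the cycles of interest use $h$: bank $x+y$, set the weights of $v$ and $h$ to zero, and add $z$ to the favourite edge of $v$.
\item To \emph{skip} $v$, when $h$ is deleted and $v$ is suppressed: give the new edge the weights of the two edges it replaces, plus $x+z$.
\end{enumerate}
In both cases, a cycle's original weight is at least its new weight plus what was banked. When we bound the new norm from below, we may replace the entries of $v$ and $h$ by the single entry $\kappa z$ after entering, and by $\kappa(x+z)$ after skipping.

First enter $s$ through $e$. The entry $|s|=x+(y+z)/2$ becomes $\kappa z\ge z/2$, so the norms in (a) and (b) fall by at most the amount banked. We may therefore assume that $w$ is zero at $s$.

Let $u_1,u_2$ be the neighbours of $s$ other than $r$. As $H$ is triangle-free, they are not adjacent to $r$ or to each other. Let $(x_i,y_i,z_i)$ be the profile of $u_i$ seen from $su_i$, and put
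\[ \nu_i=x_i+\kappa y_i+z_i/2. \]
This is at least the sum of the entries of $u_i$ and $su_i$. Let $R$ be the norm of all entries except those of $u_1,u_2,su_1,su_2,t_1,t_2$, and put $M=\nm{R,|t_1|,|t_2|}$. It suffices to prove
\begin{align}
 E&\ge\tau(t_1)+\tau(t_2)+\mu\nm{\nu_1,\nu_2,R},\label{goalA}\\
 E&\ge\nm{\nu_1,\nu_2,M}.\label{goalB}
\end{align}

Change $w$ so that $su_i$ has weight $y_i$, and so that a cycle earns exactly $x_i$ at $u_i$, plus $z_i$ if it uses the favourite edge. No cycle gains weight and the profiles are unchanged. Next subtract $\min\{y_1,y_2\}$ from both $y_1$ and $y_2$. Every cycle through $e$ uses exactly one of $su_1,su_2$, so $E$ falls by exactly this amount. Since $\nm{\kappa,\kappa}=1$, the right sides of \eqref{goalA} and \eqref{goalB} fall by no more. So we may assume
\[ \min\{y_1,y_2\}=0\qquad\text{and, by symmetry,}\qquad \nu_1\ge\nu_2. \]

For $\{i,j\}=\{1,2\}$ and $\lambda,X\ge0$, define
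\[ S_i(\lambda,X)=x_i+y_i+\lambda\nm{X,\ \kappa z_i,\ \kappa(x_j+z_j)}. \]

\begin{lem}\label{lem:step}
For $i\in\{1,2\}$, we have $E\ge\tau(t_1)+\tau(t_2)+S_i(\mu,R)$ and $E\ge S_i(1,M)$.
\end{lem}

\begin{proof}
Enter $u_i$ through $su_i$, pass to $H\ominus su_j$, and skip $u_j$. No weight lands on an edge at $r$. We obtain a smaller instance with the same root and guards, and with tip $u_i$. Apply (a) and (b) to it.
\end{proof}

\begin{lem}\label{lem:mono}
If $S_i(\lambda,X)\ge\lambda\nm{\nu_1,\nu_2,X}$ holds for some $X$, then it holds for every larger $X$.
\end{lem}

\begin{proof}
If $N\le N'$ then $\nm{N,X}-\nm{N',X}\le0$ for all $X$. If $N>N'$ then this difference is non-increasing in $X$. Take $N=\nm{\nu_1,\nu_2}$ and $N'=\nm{\kappa z_i,\kappa(x_j+z_j)}$.
\end{proof}

\subsection{Linear Estimates and the Proof of (a)}

Choose $\theta_1,\theta_2\ge0$ with sum 1, and non-negative triples $(p_i,a_i,b_i)$ with $p_i^6+a_i^6+b_i^6\le1$. The exponent conjugate to $q$ is 6, so H\"older's inequality gives
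\[
 \max_i S_i(\lambda,X)\ \ge\ \sum_{i}\theta_i\Bigl(x_i+y_i+\lambda\bigl(p_iX+a_i\kappa z_i+b_i\kappa(x_j+z_j)\bigr)\Bigr).
\]
The right side is linear. The coefficients of the three summands $x_i$, $\kappa y_i$, $z_i/2$ of $\nu_i$ are
\[
 \theta_i+\lambda\kappa\theta_jb_j,\qquad \theta_i/\kappa,\qquad 2\lambda\kappa(\theta_ia_i+\theta_jb_j),
\]
and the coefficient of $X$ is $\lambda(\theta_1p_1+\theta_2p_2)$. We use four choices. In Table~\ref{tab:rows} all coefficients are rounded down.

\begin{table}[ht]
\centering\footnotesize
\setlength{\tabcolsep}{4pt}
\begin{tabular}{c|cccc|ccc}
 &$\lambda$&$\theta_1$&$(p_1,a_1,b_1)$&$(p_2,a_2,b_2)$&summands of $\nu_1$&summands of $\nu_2$&$X$\\\hline
I&.81&.50&(0, .62, .99)&(0, .62, .99)&.725, .890, .731&.725, .890, .731&0\\
II&.81&.66&(0, .845, .925)&(0, .62, .99)&.813, 1.175, .813&.617, .605, .746&0\\
III&1&.58&(.972, .62, .68)&(.963, .45, .76)&.759, 1.033, .761&.641, .748, .654&.968\\
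IV&1&.77&(.963, .76, .43)&(.909, .20, .87)&.882, 1.371, .881&.415, .409, .423&.950
\end{tabular}
\caption{Four linear lower bounds for $\max_i S_i(\lambda,X)$.}\label{tab:rows}
\end{table}

\begin{proof}[Proof of \eqref{goalA}]
By Lemmas~\ref{lem:step} and~\ref{lem:mono}, it is enough to show that $\max_iS_i(\mu,0)\ge\mu\nm{\nu_1,\nu_2}$. Scale so that $\nu_1=1$ and $\nu_2=t\le1$. Rows I and II give the lower bounds $0.725(1+t)$ and $0.813+0.605t$. The convex function $\mu\nm{1,t}$ is at most $0.81$, $1.231$, and $1.444$ at $t=0$, $0.7$, and $1$. So it lies below the bound from row II on $[0,0.7]$, and below the bound from row I on $[0.7,1]$.
\end{proof}

\subsection{Moving the Root}

Put $a=|t_1|+|t_2|$. The next lemma collects $u_1$ and $u_2$ in full.

\begin{lem}\label{lem:move}
$E\ge\sum_{i=1}^2\bigl(x_i+y_i/2+z_i/2\bigr)+\mu M-0.0828\,a$.
\end{lem}

\begin{proof}
Call the sum $\Lambda$. Let $(x_j',y_j',z_j')$ be the profile of $t_j$ seen from $rt_j$, so that $|t_j|=x_j'+(y_j'+z_j')/2$.

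Fix $\{j,k\}=\{1,2\}$. Enter $t_j$ through $rt_j$, pass to $H\ominus rt_k$, and skip $t_k$. The path $srt_j$ becomes an edge $st_j$, and cycles through it lift to cycles through $e$ and $rt_j$. Since $H$ is triangle-free, neither $t_j$ nor $t_k$ was adjacent to $s$, so no weight has been added to an edge at $s$.

Take $s$ as the root and $st_j$ as the distinguished edge. The guards are now $u_1$ and $u_2$, with values $x_i+z_i/2$. Set the weights of $su_1$ and $su_2$ to zero and apply (a). One of the two cycles being averaged uses $su_1$ and the other uses $su_2$, so restoring these weights adds $(y_1+y_2)/2$ to the average. The heavier cycle shows that
\[ \ell_j\ge\Lambda+x_j'+y_j'+\mu\nm{R,\ \kappa z_j',\ \kappa(x_k'+z_k')}. \]
Because $\kappa>1/2$, this norm is at least
\[ M-(x_j'+y_j'/2)-\bigl((1-\kappa)x_k'+y_k'/2\bigr). \]
Add the inequalities for $j=1$ and $j=2$. Each guard $t_j$ contributes
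\[ x_j'+y_j'-\mu\bigl((2-\kappa)x_j'+y_j'\bigr)\ \ge\ -0.1656\,x_j'\ \ge\ -0.1656\,|t_j|. \]
Dividing by 2 gives the lemma.
\end{proof}

\subsection{The Proof of (b)}

\begin{proof}[Proof of \eqref{goalB}]
Scale so that $\nm{\nu_1,\nu_2,M}=1$. We must show that $E\ge1$. We begin with two easy cases.

\emph{Heavy guards.} If $a\ge1$ then \eqref{goalA} suffices. For $a\le1$, it gives $E\ge a+\mu(1-a^q)^{1/q}$. This function is concave, exceeds $1.003$ at $a=1/2$, and equals 1 at $a=1$. So we may assume that $a<1/2$.

\emph{A heavy edge $su_1$.} Suppose that $y_2=0$ and $y_1\ge x_2$. Replacing $\nu_1,\nu_2$ by $\kappa z_1,\kappa(x_2+z_2)$ lowers the norm by at most $x_1+\kappa y_1+(1-\kappa)x_2\le x_1+y_1$. Thus $E\ge S_1(1,M)\ge1$. So we may assume that either $y_1=0$, or $y_2=0$ and $y_1<x_2$. In both cases
\begin{equation}\label{yloss}
 (\kappa-\tfrac12)(y_1+y_2)\le0.11\,\nu_2.
\end{equation}

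We now have four linear lower bounds for $E$:
\begin{align*}
 f_1&=0.759\,\nu_1+0.641\,\nu_2+0.968\,M,\\
 f_2&=0.881\,\nu_1+0.409\,\nu_2+0.950\,M,\\
 f_3&=0.879\,\nu_1+0.819\,\nu_2+0.889\,M-0.021,\\
 f_4&=\nu_1+0.89\,\nu_2+0.717\,M.
\end{align*}
The first two come from Lemma~\ref{lem:step} and rows III and IV. The third is the average of row III and Lemma~\ref{lem:move}. Here we use $a<1/2$, and the fact that in Lemma~\ref{lem:move} the summands of each $\nu_i$ have coefficients $1$, $1/(2\kappa)>0.890$, and $1$. The fourth follows from Lemma~\ref{lem:move}, \eqref{yloss}, and $a\le2^{1/6}M$.

Let $P=(\nu_1,\nu_2)$. Then $M=m(P)$, where $m(\nu_1,\nu_2)=(1-\nu_1^q-\nu_2^q)^{1/q}$. The function $m$ is concave, so after this substitution each $f_k$ is a concave function of $P$. Table~\ref{tab:points} gives lower bounds for these functions at five points.

\begin{table}[ht]
\centering
\begin{tabular}{l|c|cccc}
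 &$m$&$f_1$&$f_2$&$f_3$&$f_4$\\\hline
$P_1=(0.25,\,0.25)$&0.672&1.0004&&1.0009&\\
$P_2=(0.39,\,0.155)$&0.626&1.0013&1.0016&1.0052&\\
$P_3=(0.48,\,0.145)$&0.549&&1.0037&1.0077&1.0026\\
$P_4=(0.72,\,0)$&0.392&&1.0067&&1.0010\\
$P_5=(0.35,\,0.35)$&0.497&&&1.0151&1.0178
\end{tabular}
\caption{Lower bounds for $m$ and $f_1,\ldots,f_4$.}\label{tab:points}
\end{table}

If $P$ is the origin then $E\ge S_1(1,M)\ge1$. Otherwise the ray from the origin through $P$ has slope in $[0,1]$. It meets the polygonal path $P_1P_2P_3P_4$ at a point $Q$, then the path $P_5P_3P_4$ at a point $Q'$ (possibly equal to $Q$), and finally the curve $m=0$ at a point $Q''$. There are three cases.
\begin{enumerate}
\item $P=tQ$ with $t\le1$. By concavity, $f_k(Q)\ge1$ for some $k\in\{1,2\}$. Put $X=t\,m(Q)\le m(P)=M$. Row III or IV gives
\[ \max_iS_i(1,X)\ge t\,f_k(Q)\ge t=\nm{\nu_1,\nu_2,X}. \]
By Lemmas~\ref{lem:mono} and~\ref{lem:step}, $E\ge1$.
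\item $P$ lies strictly between $Q$ and $Q'$. Then $P$ is in the convex hull of $P_1,P_2,P_3,P_5$, so $E\ge f_3(P)\ge1$.
\item $P$ lies on the segment $Q'Q''$. By concavity, $f_4(Q')\ge1$. For $t\in[0,1]$ we have $\nm{1,t}\le1+0.89t$, since the left side is convex and the inequality holds at both ends. Hence $f_4(Q'')\ge1$, and so $E\ge f_4(P)\ge1$.\qedhere
\end{enumerate}
\end{proof}

This completes the proofs of Proposition~\ref{prop} and Theorem~\ref{thm:main}.

\section{Proof of Theorem~\ref{thm:collinear}}\label{sec:collinear}

Adding edges cannot create collinear sets, so we may assume that $G$ is a triangulation. Following \cite{dm}, a cycle $C$ of $\dual{G}$ \emph{caresses} a face of $\dual{G}$ if it meets that face in a single non-empty path. A \emph{chord path} for $C$ is a path with both ends on $C$ that is otherwise disjoint from $C$. We need two results from \cite[Section~2.1]{dm}. The first rests on the characterization of collinear sets by Da Lozzo et al.\ \cite{dalozzo}.

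\begin{lem}[Dujmovi\'c and Morin]\label{lem:dm}
Let $G$ be a triangulation and let $C$ be a cycle of $\dual{G}$.
\begin{enumerate}
\item[(i)] If $C$ caresses $k$ faces of $\dual{G}$, then $G$ has a collinear set of size at least $k/4$.
\item[(ii)] If $P$ is a chord path for $C$, then each of the two faces of $C\cup P$ incident with $P$ contains a face of $\dual{G}$ that $C$ caresses.
\end{enumerate}
\end{lem}

The plan is to find a subgraph of $\dual{G}$ with many subdivided 3-faces or 4-faces, and then to use Proposition~\ref{prop} to caress many of them.

\subsection{Creating Separating Triangles}

Contracting an edge that lies in no separating triangle turns a triangulation with at least five vertices into a triangulation. In the dual, this is the operation $\ominus$.

\begin{lem}\label{lem:sep}
By such contractions, every $n$-vertex triangulation can be turned into one with at least $(n-7)/52$ separating triangles.
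\end{lem}

\begin{proof}
Among the triangulations that can be reached, choose one that maximizes $n'+4s$, where $n'$ counts its vertices and $s$ counts its separating triangles. Since $n'+4s\ge n$, it suffices to show that $n'\le7$ or $n'\le48s$. Suppose that both fail.

The \emph{wheel} of a vertex $v$ consists of the edges of the faces at $v$. Each edge lies in four wheels, so at most $12s<n'/4$ wheels contain an edge of a separating triangle. By Euler's formula, more than $n'/4$ vertices have degree at most 6. So some vertex $v$ of degree at most 6 has no such edge in its wheel. Its neighbours induce a chordless cycle of length at least 4.

Contract an edge $uu'$ of this cycle. The edge $uu'$ lies in no $K_4$. Indeed, the two triangles on $uu'$ in such a $K_4$ would be faces, so the $K_4$ would contain $v$, and the neighbours of $v$ would span a triangle. Consequently the separating triangles remain separating and remain distinct.

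If no new separating triangle appears, then the wheel of $v$ keeps its property, the degree of $v$ has dropped by one, and we repeat. A vertex of degree 3 is surrounded by a separating triangle, so $s$ grows within three contractions. This increases $n'+4s$, a contradiction.
\end{proof}

\subsection{Triangles, Rails, and Rungs}

\begin{proof}[Proof of Theorem~\ref{thm:collinear}]
By Lemma~\ref{lem:sep}, $\dual{G}$ contains a subdivision of a 3-connected cubic plane graph $H$ with $s=\Omega(n)$ nontrivial 3-edge-cuts. Fix a vertex of $H$ and take, for each such cut, the side that avoids it. Separating triangles do not cross, so these $s$ sets form a forest under inclusion.

Suppose the forest has $\ell$ leaves. At least $s-2\ell$ nodes have exactly one child, and they form at most $2\ell$ maximal descending paths. These paths contain at least $(s-8\ell)/4$ disjoint subpaths with four nodes. So there are at least $s/12$ leaves or at least $s/12$ such subpaths. In each case we build a 3-connected cubic graph $H'$ with at least $s/12$ \emph{marked} vertices or edges.

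\emph{Many leaves.} Each leaf $Y$ contains a cycle. By Menger's Theorem there are three disjoint paths in $Y$ from this cycle to the three cut edges. Keep only the cycle and these paths. The cycle now bounds a face, which we call a \emph{site}. Let $H'$ be obtained from $H$ by contracting each leaf to a marked vertex.

\emph{Many subpaths.} Each subpath, with the child of its last node, is a chain $Y_0\supset\cdots\supset Y_4$. The regions $Y_0\setminus Y_4$ of different chains are disjoint. For $1\le i\le4$, contracting $Y_i$ and the complement of $Y_{i-1}$ gives a 3-connected cubic graph. It has three internally disjoint paths between the two contracted vertices. Deleting these two vertices leaves it connected, so it also has a \emph{rung}: a path that joins the interiors of two of the three paths and otherwise avoids them.

Over the four layers we get three disjoint \emph{rails} and four rungs. Two of the rungs join the same pair of rails. Inside the region keep only the rails and these two rungs. The two rungs and the rail segments between them form a cycle. The rest of the graph is connected through the third rail, so this cycle bounds a face, which is the site of the chain.

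To obtain $H'$, delete one of the two rungs of each site, mark the other, and suppress vertices of degree 2. Along the 3-edge-cuts, each layer has been replaced by three parallel edges or by a $K_4$, so $H'$ is 3-connected.

In either case, choose any root in $H'$. Give weight 1 to each marked edge that is not at the root, and put $w(v,h)=1$ for each marked vertex $v$ other than the root. All other weights are zero. By Proposition~\ref{prop}(b), some cycle of $H'$ contains $\Omega(n^{5/6})$ marked elements. Lift it to a cycle $C$ of $\dual{G}$, using only the parts that we kept.

Whenever the cycle contains a marked element, $C$ meets the boundary of the corresponding site in a single path. The rest of that boundary is a chord path for $C$. By Lemma~\ref{lem:dm}(ii), the site contains a face of $\dual{G}$ caressed by $C$. Distinct sites have disjoint interiors, so Lemma~\ref{lem:dm}(i) completes the proof.
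\end{proof}

\section{Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

As in \cite{gw}, we substitute a graph recursively into a set of marked vertices that no cycle covers. Our graph is built from Tutte's fragment \cite{tutte} and an odd prism, which are also the ingredients of the Barnette--Bos\'ak--Lederberg graph (see \cite{hm}). The gain comes from making every fragment demand a spoke of the prism.

\subsection{Nine Vertices in Tutte's Fragment}

Let $T$ be the triangulation with vertices $o$ and $a_i,b_i,c_i$ for $1\le i\le3$, whose sixteen faces are
\[ oa_jb_i,\qquad a_jb_ic_i,\qquad a_ic_jc_k,\qquad c_1c_2c_3\qquad(\{i,j,k\}=\{1,2,3\}). \]
Root $\dual{T}$ at the face $oa_1b_3$, and call the edge dual to $oa_1$ \emph{special}. Deleting the root leaves Tutte's fragment. Mark the four faces at $b_1$, together with
\[ oa_1b_2,\qquad a_1c_2c_3,\qquad a_3b_2c_2,\qquad a_2b_3c_3,\qquad c_1c_2c_3. \]

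\begin{lem}\label{lem:nine}
A cycle of $\dual{T}$ that contains the root but not the special edge misses one of the nine marked vertices.
\end{lem}

\begin{proof}
Suppose not. Colour the vertices of $T$ red and blue according to their side of the cycle. Each colour class is connected, and no marked face is monochromatic. We may assume that $o$ and $a_1$ are red and $b_3$ is blue. The face $oa_1b_2$ makes $b_2$ blue.

Now $b_2$ needs a blue neighbour and $a_3b_2c_2$ is marked, so exactly one of $a_3,c_2$ is blue. In the same way, exactly one of $a_2,c_3$ is blue. The face $a_1c_2c_3$ makes $c_2$ or $c_3$ blue. The remaining argument is symmetric in the indices 2 and 3, so assume that $c_2$ is blue. Then $a_3$ is red, and the face $oa_3b_1$ makes $b_1$ blue.

If $c_3$ is blue, then $a_2$ is red and the face $c_1c_2c_3$ makes $c_1$ red. Then $b_1$ has no blue neighbour. If $c_3$ is red, then $a_2$ is blue and the face $a_2b_1c_1$ makes $c_1$ red. Then $\{b_2,c_2\}$ is a blue component that does not contain $b_3$. Both outcomes are contradictions.
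\end{proof}

\subsection{Thirteen Fragments on a Prism}

Take the heptagonal prism, which is two 7-cycles joined by seven \emph{spokes}, and choose a root. Replace each of its other thirteen vertices by a copy of the fragment, so that the special edge is the spoke. The result $J$ is a 3-connected cubic planar graph with 117 marked vertices.

\begin{lem}\label{lem:prism}
A cycle through the root of $J$ contains at most 108 marked vertices.
\end{lem}

\begin{proof}
Consider the corresponding cycle of the prism. By Lemma~\ref{lem:nine}, a visited fragment contributes at most 8 marked vertices, or at most 9 if its spoke is used. The number of spokes used is even, so it is at most six. If some fragment is missed, the total is at most $12\cdot9=108$.

Otherwise the cycle is Hamiltonian in the prism. Start from an unused spoke. In each direction the cycle follows both 7-cycles up to the first used spoke, and these two spokes close it up. So it uses exactly two spokes, and the total is at most $13\cdot8+4=108$.
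\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $H_0$ be a rooted $K_4$. Obtain $H_{k+1}$ from $J$ by replacing each marked vertex with a copy of $H_k$ minus its root. Each $H_k$ is 3-connected, cubic, and planar, and has at least $117^k$ vertices.

Let $L_k$ be the maximum length of a cycle through the root of $H_k$. Lemma~\ref{lem:prism} gives $L_{k+1}\le108L_k+|V(J)|$, so $L_k=O(108^k)$. A cycle of $H_{k+1}$ either stays inside one copy of $H_k$ or meets each copy in at most one path. Hence
\[ c(H_{k+1})\le\max\{c(H_k),\ 117L_k+|V(J)|\}, \]
and so $c(H_k)=O(108^k)=O(|V(H_k)|^\sigma)$.
\end{proof}

\section{Discussion}

We have narrowed the gaps but not closed them. The circumference exponent of 3-connected cubic graphs lies between $5/6$ and $\log_9 8$. In the planar case it lies between $5/6$ and $\log_{117}108$, and the same bounds hold for collinear sets.

The constants in Section~\ref{sec:main} were chosen to keep the verification short. Going substantially further will probably require a version of Proposition~\ref{prop}(a) that protects more than two vertices. A natural next target is an exponent suggested by Liu, Yu, and Zhang \cite{lyz}, which our argument does not reach.

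\begin{conj}
Every $n$-vertex 3-connected cubic graph has a cycle of length $\Omega(n^{\log_5 4})$, where $\log_5 4\approx0.861$.
\end{conj}

\end{document}
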